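\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\newcommand{\IR}{\mathbb{R}}
\newcommand{\IN}{\mathbb{N}}
\newcommand{\IE}{\mathbb{E}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{prob}[thm]{Problem}

\begin{document}

\title[Menshov's theorems for orthonormal systems]{Menshov's theorems for general orthonormal systems and for elliptic eigenfunctions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is proved that an orthonormal system on $[0,1]$ which approximates Lipschitz functions at the Jackson rate $1/n$ represents, in any order, every finite measurable function by an almost everywhere convergent series. No slower rate has this property. For uniformly bounded systems in their given order, the rate $\omega(n)/n$ guarantees representation if and only if $\sum 1/(n\omega(n))=\infty$. If this series converges, there is a uniformly bounded complete Euclidean system with that rate.

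Both the representation theorem and the correction theorem of Menshov are proved for every orthonormal eigenbasis of an elliptic operator on a closed manifold, in any order. The representation theorem is also proved on open manifolds and for orthogonal polynomials with an arbitrary weight of bounded support in $\IR^d$.
\end{abstract}

\maketitle

\section{Introduction}

The problem of representing arbitrary measurable functions by series was raised by N.N. Luzin in 1915. D.E. Menshov \cite{M41} proved that every measurable, almost everywhere (a.e.) finite function is the sum of an a.e. convergent trigonometric series. He also proved \cite{M42} that such a function can be corrected on a set of arbitrarily small measure so that its Fourier series converges uniformly. Much later work has asked which other orthonormal systems (ONS) have these properties (see \cite{T60}, \cite{U64}, \cite{TO}).

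For representation by series convergent in measure, completeness is enough, as A.A. Talalyan showed (see \cite{T60}). For convergence a.e., F.G. Arutyunyan \cite{Ar} obtained the representation theorem for a class containing the bases of $C[0,1]$ and the trigonometric, Walsh and Haar systems with their rearrangements. N.B. Pogosyan \cite{Po} treated bounded complete systems when the terms of the series may be rearranged. However, B.S. Kashin \cite{Ka76} constructed a complete ONS (CONS) for which the representation theorem fails, and K.S. Kazarian \cite{K04}, \cite{K06} showed that it can fail in the strongest way. An ONS $\{\varphi_n\}$ is called \emph{Euclidean} if $\sum a_n\varphi_n$ converges a.e. when $\{a_n\}\in l^2$ and diverges a.e. when $\{a_n\}\notin l^2$. Such a system represents only functions from $L^2$. In \cite{K19} Kazarian constructed a complete Euclidean system which is uniformly bounded.

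Thus completeness, uniform boundedness and the a.e. convergence of $L^2$ expansions do not together imply Menshov's theorem. We show that Jackson's inequality does imply it, and we find the exact rates of approximation at which the implication breaks down.

All functions are real-valued. We call an ONS $\Phi=\{\varphi_n\}_{n=1}^\infty$ a \emph{Menshov system} if for every measurable a.e. finite $f$ and every $N$ there are coefficients such that
\[
\sum_{n>N}a_n\varphi_n=f\quad\mbox{a.e.},\qquad \sum_{n>N}|a_n|^p<\infty\quad\mbox{for all } p>2 .
\]
Taking $f=-\varphi_1$ and $N=1$, we see that a Menshov system has a nontrivial series converging to zero a.e. For an ONS on $[0,1]$, with Fourier sums $S_nf$, put
\[
\delta_n(\Phi)=\sup\{\|f-S_nf\|_2:\ f\in C_c^\infty(0,1),\ \|f'\|_\infty\le1\}.
\]
Jackson's inequality is the estimate $\delta_n(\Phi)=O(1/n)$. Below, $\omega(n)$ is a positive nondecreasing sequence.

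\begin{thm}\label{t:1}
{\rm(a)} If $\Phi$ is an ONS on $[0,1]$ with $\liminf_{n} n\delta_n(\Phi)<\infty$, then every rearrangement of $\Phi$ is a Menshov system.

{\rm(b)} If $\omega(n)\to\infty$, there is a uniformly bounded CONS $\Phi$ with $\delta_n(\Phi)=O(\omega(n)/n)$ which has a Euclidean rearrangement.
\end{thm}

For uniformly bounded systems in their given order there is more room, and the boundary is again exact.

\begin{thm}\label{t:2}
{\rm(a)} If $\sum_{n}\frac1{n\omega(n)}=\infty$, then every uniformly bounded ONS $\Phi$ on $[0,1]$ with $\delta_n(\Phi)=O(\omega(n)/n)$ is a Menshov system.

{\rm(b)} If $\sum_{n}\frac1{n\omega(n)}<\infty$, there is a uniformly bounded complete Euclidean system $\Theta$ with $\delta_n(\Theta)=O(\omega(n)/n)$.
\end{thm}

The positive results use neither a group structure nor a Carleson theorem, and they need no asymptotics of the individual functions. The method therefore applies to the systems which arise in geometry and spectral theory.

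\begin{thm}\label{t:3}
Let $X$ be a smooth manifold without boundary, of dimension $d\geq1$, with a smooth positive density $\mu$. Let $\cL$ be an elliptic differential operator of order $m\ge1$ on $X$ with smooth real coefficients. Let $\Phi$ be a CONS in $L^2(\mu)$ with $\cL\varphi_n=\lambda_n\varphi_n$, enumerated in any order.

{\rm(a)} $\Phi$ is a Menshov system.

{\rm(b)} Suppose that $\mu(X)<\infty$. For every measurable a.e. finite $f$ and every $\varepsilon>0$ there is a bounded continuous $F$, with $\mu\{F\ne f\}\le\varepsilon$, whose Fourier series with respect to $\Phi$ converges to $F$ uniformly on every compact subset of $X$.
\end{thm}

In particular, both theorems of Menshov hold in their classical form for the Laplace eigenfunctions of every closed Riemannian manifold. Since no boundary conditions are prescribed, Theorem \ref{t:3} also covers the Dirichlet eigenfunctions of an arbitrary bounded open subset of $\IR^d$.

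The correction theorem is known for abelian groups of finite dimension by the work of S.V. Kislyakov (see \cite{KP} and its references), and Kashin \cite{Ka89} proved an analogue for discrete orthonormal systems. Z. Avetisyan, M. Grigoryan and M. Ruzhansky \cite{AGR} obtained a correction theorem for general bases, including spherical harmonics, with convergence in $L^1$. To our knowledge, uniform convergence is new already for the two-dimensional sphere.

\begin{thm}\label{t:4}
Let $w\ge0$ be a nonzero integrable function of bounded support in $\IR^d$. Let $\Phi$ be an ONS of algebraic polynomials in $L^2(w\,dx)$ whose elements of degree at most $k$ span the polynomials of degree at most $k$, for each $k$. Then every rearrangement of $\Phi$ is a Menshov system.
\end{thm}

We describe the main idea. Multiply a given function by a rapidly oscillating Gaussian field. The approximation hypothesis places the product, up to a small error, in the span of a set of basis functions whose size is comparable with the number of degrees of freedom of the field. Its Fourier coefficients are then dominated by independent Gaussian variables, so its partial sums are dominated by a random walk, in any order. For the correction theorem these local estimates must hold at all points at once. This is achieved with the Gaussian correlation inequality.

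The counterexamples use A.M. Olevskii's method of dissolving functions by Haar matrices \cite{O66}. Two further ideas come from Kazarian's papers: large partial sums are produced on a whole range of scales, and the blocks are classified by the share of the dissolved function. The new device is to put spikes on the Rademacher functions attached to long Haar intervals. It allows short blocks and the simultaneous dissolution of many functions. It also gives a short proof of the theorem of \cite{K19}, with the bound $5$ in place of any $M>1+\sqrt2$. One case is not settled here.

\begin{prob}
What is the exact condition on $\omega$ in Theorem \ref{t:2} if uniform boundedness is not assumed?
\end{prob}

Section \ref{s:2} collects notation and auxiliary results. The representation theorems are proved in Section \ref{s:3}, and the correction theorem in Section \ref{s:4}. The Euclidean systems are constructed in Section \ref{s:5}.

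\section{Definitions and auxiliary results}\label{s:2}

Let $\Phi$ be an ONS on a $\sigma$-finite measure space $(X,\mu)$. For $\Lambda\subset\IN$ we write
\[
S_\Lambda f=\sum_{n\in\Lambda}\langle f,\varphi_n\rangle\varphi_n,\qquad S_n=S_{\{1,\dots,n\}},\qquad S^*f=\sup_n|S_nf| .
\]
A $\Phi$-polynomial is a finite linear combination of the $\varphi_n$. The characteristic function of a set $E$ is denoted by $I_E$. The symbol $|\cdot|$ denotes the Euclidean norm of a vector, the cardinality of a finite set, or the Lebesgue measure of a subset of $[0,1]$. A dyadic interval of integers is a set $\{(k-1)2^l+1,\dots,k2^l\}$.

The letter $\gamma$, with or without indices, denotes independent standard Gaussian variables. A \emph{Gaussian field} is a finite sum $u=\sum_k\gamma_kf_k$ with $f_k\in L^2(\mu)$. We put
\[
\cov(u)=\sup\{\IE\langle u,f\rangle^2:\ \|f\|_2\le1\}.
\]
This quantity does not increase under $S_\Lambda$, and it is subadditive on independent fields. For $R\in\IN$ define on $[0,1]^d$
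\[
G_R(x)=R^{-d/2}\sum_{k\in\{1,\dots,R\}^d}\big(\gamma_k\cos2\pi k\cdot x+\gamma_k'\sin2\pi k\cdot x\big).
\]
A direct computation and Bessel's inequality give
\begin{equation}\label{e:G}
\IE G_R(x)^2=1,\quad \IE|\partial^\alpha G_R(x)|^2\le(2\pi R)^{2|\alpha|},\quad \cov(G_R)\le R^{-d},
\end{equation}
where $|\alpha|$ is the order of the derivative and $\cov$ refers to Lebesgue measure.

The next lemma is a standard Gaussian comparison.

\begin{lem}\label{l:comp}
For every Gaussian field $u$ and all real numbers $c_n$,
\[
\IE\sup_k\Big|\sum_{n\le k}\langle u,\varphi_n\rangle c_n\Big|^2\le4\cov(u)\sum_nc_n^2 .
\]
\end{lem}

\begin{proof}
By monotone convergence we may restrict $n$ to a finite range. Put $\kappa=\cov(u)$. The Gaussian vector $a=(\langle u,\varphi_n\rangle)_n$ has covariance matrix $\Gamma\le\kappa\,\mathrm{Id}$. Let $a'$ be an independent centred Gaussian vector with covariance $\kappa\,\mathrm{Id}-\Gamma$. The supremum is a convex function of $a$, so by Jensen's inequality its mean does not decrease when $a$ is replaced by $a+a'$. The coordinates of $a+a'$ are independent with variance $\kappa$, and Doob's inequality applies.
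\end{proof}

In the setting of Theorem \ref{t:3} the functions $\varphi_n$ are smooth. If $\cL^*$ is the formal adjoint of $\cL$, then
\begin{equation}\label{e:adj}
\lambda_n\langle u,\varphi_n\rangle=\langle\cL^*u,\varphi_n\rangle\qquad\mbox{for } u\in C_c^\infty(X).
\end{equation}
We include a proof of the following familiar estimates.

\begin{lem}\label{l:spec}
Let $\Phi$ be as in Theorem \ref{t:3}.

{\rm(a)} If $Y$ is a compact subset of a chart, then
\[
\sum_{|\lambda_n|\le T^m}|\partial^\alpha\varphi_n(x)|^2\le C_{Y,\alpha}T^{d+2|\alpha|}\qquad(x\in Y,\ T\ge1).
\]

{\rm(b)} If $u\in C_c^\infty(X)$, then $S_nu\to u$ uniformly on compact sets.
\end{lem}

\begin{proof}
(a) Let $f$ be a finite combination of the $\varphi_n$ with $|\lambda_n|\le T^m$, and let $\|f\|_2=1$. Fix $s\in\IN$ with $ms>d/2+|\alpha|$, and a smooth cutoff $\chi$ in the chart, equal to $1$ near $Y$. The interior estimate for the elliptic operator $\cL^s$ (see \cite[Chapter 5, \S11]{Ta}) gives
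\[
\|\chi f\|_{H^{ms}}\le C(\|\cL^sf\|_2+\|f\|_2)\le 2CT^{ms}.
\]
By Fourier inversion and the Cauchy inequality,
\[
\|\partial^\alpha(\chi f)\|_\infty\le CT^{d/2+|\alpha|}\big(\|\chi f\|_2+T^{-ms}\|\chi f\|_{H^{ms}}\big)\le C'T^{d/2+|\alpha|}.
\]
Now take the supremum of $|\partial^\alpha f(x)|^2$ over all such $f$.

(b) By (a), the function $\sum_n(1+|\lambda_n|)^{-2d}\varphi_n^2$ is bounded on compact sets. By (\ref{e:adj}), $\sum_n(1+|\lambda_n|)^{2d}\langle u,\varphi_n\rangle^2<\infty$. The Cauchy inequality shows that $S_nu$ converges uniformly on compact sets. The limit is $u$ because $\Phi$ is complete.
\end{proof}

Let $r_0,r_1,\dots$ be the Rademacher functions and $W_0,W_1,\dots$ the Walsh functions in Paley's order, so that $W_{2^p}=r_p$. The span $\cE^p$ of $W_0,\dots,W_{2^p-1}$ consists of the functions which are constant on the dyadic intervals of length $2^{-p}$. Khintchine's inequality $\|\sum c_ir_i\|_4^4\le3|c|^4$, the Paley--Zygmund inequality and symmetry give
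\begin{equation}\label{e:PZ}
\Big|\Big\{x:\ \Big|y+\sum_ic_ir_i(x)\Big|\ge\frac{|c|}2\Big\}\Big|\ge\frac3{32}\qquad\mbox{for every } y\in\IR .
\end{equation}
We also use three known theorems.

\begin{prop}\label{p:known}
{\rm(a) (Billard, Sj\"olin; see \cite{Sj})} For $c\in l^2$,
\[
\Big\|\sup_k\Big|\sum_{n\le k}c_nW_n\Big|\Big\|_2\le C|c| .
\]

{\rm(b) (see \cite{CK})} If functions $f_1,\dots,f_N$ satisfy $\|\sum c_nf_n\|_4\le B|c|$ for all $c\in\IR^N$, then $\|\max_k|\sum_{n\le k}c_nf_n|\|_4\le CB|c|$ with an absolute constant $C$.

{\rm(c) (Royen; see \cite{Ro}, \cite{LM})} If $\IP$ is a centred Gaussian measure on $\IR^N$ and $K_1,K_2$ are closed convex sets symmetric about the origin, then $\IP(K_1\cap K_2)\ge\IP(K_1)\IP(K_2)$.
\end{prop}

\section{Representation of measurable functions}\label{s:3}

\subsection{Construction of the representing series}

\begin{lem}\label{l:red}
Let $\cD$ be a dense subset of $L^2(\mu)$. Suppose that for every $g\in\cD$, every measure $\nu\le\mu$ with $\nu(X)\le1$, and every $\eta>0$, there are independent Gaussian fields $u_1,\dots,u_J$ and finite sets $\Lambda_1,\dots,\Lambda_J\subset\IN$ such that, with $P_j=S_{\Lambda_j}u_j$ and $P=\sum_jP_j$,
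\begin{itemize}
\item[(i)] $\sum_j\IE u_j(x)^2=g(x)^2$ a.e.;
\item[(ii)] $\sum_j\IE\|u_j-P_j\|_2^2\le\eta$ and $\sum_j\cov(u_j)\le\eta$;
\item[(iii)] $S^*P\le\max_k|P_1+\dots+P_k|+Z$, where $Z\ge0$ is a random function with $\IE\int\min(1,Z)\,d\nu\le\eta$.
\end{itemize}
Then $\Phi$ is a Menshov system.
\end{lem}

\begin{proof}
Given $f$, choose $\nu\le\mu$ equivalent to $\mu$ with $\nu(X)\le1$ and $f\in L^2(\nu)$. Then $\cD$ is dense in $L^2(\nu)$. The functional
\[
[v]=\int|v|^{1/2}d\nu
\]
is subadditive, and $[v]\le\|v\|_{L^2(\nu)}^{1/2}\le\|v\|_2^{1/2}$. Since $|1-y|^{1/2}=1-y/2-y^2/8+O(|y|^3)$ on $\IR$, we can fix $t\in(0,1)$ with
\[
q:=\IE|1-t\gamma|^{1/2}<1 .
\]
Put $c=(1-q)/4$ and $q_1=(1+q)/2<1$.

We claim that for any $v\in L^2(\nu)$, $N\in\IN$, $p>2$ and $\varepsilon>0$ there is a $\Phi$-polynomial $Q=\sum_{n>N}a_n\varphi_n$ with
\begin{equation}\label{e:step}
[v-Q]+c\,[\min(1,S^*Q)]+\|a\|_{l^p}\le q_1[v]+\varepsilon .
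\end{equation}
Choose $g\in\cD$ with $[tv-g]\le\varepsilon/4$ and apply the hypothesis with a small $\eta$. Put $Q=P-S_NP$ and
\[
u=\sum_ju_j,\quad u^*=\max_k\Big|\sum_{j\le k}u_j\Big|,\quad e=\max_k\Big|\sum_{j\le k}(u_j-P_j)\Big|+|S_NP| .
\]
Then $|Q-u|\le e$ and $S^*Q\le u^*+e+Z$. By (i), $u(x)$ is distributed as $g(x)\gamma$. Doob's inequality gives $\IE u^*(x)^2\le4g(x)^2$. Hence
\[
\IE[v-u]\le q[v]+[tv-g],\qquad \IE[u^*]\le\sqrt2\,[g]\le\sqrt2\,([v]+[tv-g]).
\]

The remaining terms tend to zero with $\eta$. Indeed, $\IE\|e\|_2^2\le2(4+N)\eta$ by (ii) and Doob's inequality, and $\IE[\min(1,Z)]\le\sqrt\eta$ by (iii). The coefficients $a_n$ are Gaussian, with $\IE a_n^2\le\eta$ and $\sum\IE a_n^2\le\|g\|_2^2$, so
\[
\IE\|a\|_{l^p}^p\le C_p\,\eta^{p/2-1}\|g\|_2^2 .
\]
Since $q+\sqrt2\,c\le q_1$, the mean of the left side of (\ref{e:step}) is at most $q_1[v]+\varepsilon$ for small $\eta$. Some realization therefore satisfies (\ref{e:step}).

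Now put $v_0=f$ and $v_k=v_{k-1}-Q_k$, where $Q_k$ is given by the claim for $v=v_{k-1}$, $p=2+1/k$ and $\varepsilon=2^{-k}$. We take the indices in $Q_k$ beyond the prescribed $N$ and beyond all indices used before. From $[v_k]\le q_1[v_{k-1}]+2^{-k}$ we get $\sum_k[v_k]<\infty$. So all three terms on the left of (\ref{e:step}) are summable over $k$. It follows that $v_k\to0$ and $S^*Q_k\to0$ a.e. Thus $\sum_kQ_k$, written as a series in $\Phi$, converges to $f$ a.e., and its coefficients belong to $l^p$ for every $p>2$.
\end{proof}

\subsection{A criterion which does not depend on the order}

\begin{prop}\label{p:crit}
Let $\cD$ be dense in $L^2(\mu)$, and let $Y_1\subset Y_2\subset\dots$ be measurable sets with union $X$. Suppose that for every $g\in\cD$ and $\eta>0$ there are Gaussian fields $v_j$ and sets $\Lambda_j\subset\IN$, $j=1,2,\dots$, such that
\[
\IE v_j(x)^2=g(x)^2,\qquad\cov(v_j)\to0,\qquad\IE\|v_j-S_{\Lambda_j}v_j\|_2^2\le\eta,
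\]
and
\begin{equation}\label{e:crit}
\sup_j\ \cov(v_j)\sum_{n\in\Lambda_j}\int_{Y_l}\varphi_n^2\,d\mu<\infty\qquad\mbox{for every } l .
\end{equation}
Then every rearrangement of $\Phi$ is a Menshov system.
\end{prop}

\begin{proof}
The hypothesis is invariant under rearrangement, so it suffices to verify the conditions of Lemma \ref{l:red} for $\Phi$. Fix $g,\nu,\eta$, and take the fields $v_j$ independent.

Deleting from $\Lambda_j$ the indices $n\le M$ increases the mean square error by at most $M\cov(v_j)$. Deleting a sufficiently remote tail increases it by at most $\eta$. After passing to a subsequence we may therefore assume that the $\Lambda_j$ are finite, that each lies to the left of all later ones, that $\cov(v_j)\le\eta$, and that the errors are at most $3\eta$.

Choose $Y=Y_l$ with $\nu(X\setminus Y)\le\eta$ and put $Z_j=I_Y\,S^*(S_{\Lambda_j}v_j)$. Apply Lemma \ref{l:comp} with $c_n=\varphi_n(x)I_{\Lambda_j}(n)$. By (\ref{e:crit}), $\IE\int Z_j^2\,d\nu\le B$ with $B$ independent of $j$. Consequently
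\[
\sum_{k\ge1}4^k(\IP\times\nu)\{Z_j>2^k\eta\}\le 2B\eta^{-2}.
\]
For each $j$ there is thus some $k\le2B\eta^{-3}+1$ with
\begin{equation}\label{e:pig}
(\IP\times\nu)\{Z_j>2^k\eta\}\le4^{-k}\eta .
\end{equation}
One value of $k$ occurs for infinitely many $j$. Keep $J=4^k$ of these indices, renumber them increasingly, and put $u_j=2^{-k}v_j$.

Conditions (i) and (ii) hold with $3\eta$ in place of $\eta$. Since the sets $\Lambda_j$ follow one another, the inequality in (iii) holds with $Z=\max_{j\le J}S^*P_j$. By (\ref{e:pig}) we have $(\IP\times\nu)\{Z>\eta\}\le2\eta$, and so $\IE\int\min(1,Z)\,d\nu\le3\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:1}{\rm(a)}]
Let $g\in\cD=C_c^\infty(0,1)$. For $k\le R$ the derivatives of $g(x)\cos2\pi kx$ and $g(x)\sin2\pi kx$ are $O(R)$. Hence
\begin{equation}\label{e:jack}
\IE\|gG_R-S_n(gG_R)\|_2^2\le C_gR^2\delta_n(\Phi)^2,\qquad\cov(gG_R)\le C_g/R .
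\end{equation}
Let $n$ tend to infinity along a sequence on which $n\delta_n(\Phi)$ is bounded. Take the fields $gG_R$ with $R=\lfloor\beta n\rfloor$ and the sets $\Lambda=\{1,\dots,n\}$. If $\beta>0$ is small enough, the errors are at most $\eta$. Since $n/R$ is bounded, (\ref{e:crit}) holds with $Y_l=[0,1]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:3}{\rm(a)}]
Let $g\in\cD=C_c^\infty(X)$, and let the sets $Y_l$ be compact. Choose finitely many charts, each identified with $(0,1)^d$, and smooth functions $\chi_i$ compactly supported in them, with $\sum\chi_i^2=1$ on the support of $g$. Put
\[
v_R=\sum_ig\chi_iG_R^{(i)},
\]
where the $G^{(i)}_R$ are independent copies of $G_R$ in these charts. By (\ref{e:G}),
\[
\IE v_R(x)^2=g(x)^2,\qquad\cov(v_R)\le CR^{-d},\qquad\IE\|\cL^*v_R\|_2^2\le CR^{2m}.
\]
Let $\Lambda_R=\{n:|\lambda_n|\le(AR)^m\}$. By completeness and (\ref{e:adj}),
\[
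\IE\|v_R-S_{\Lambda_R}v_R\|_2^2\le(AR)^{-2m}\,\IE\|\cL^*v_R\|_2^2\le CA^{-2m}\le\eta
\]
for a large constant $A$. Condition (\ref{e:crit}) follows from Lemma \ref{l:spec}(a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:4}]
After an affine change of variables, $w$ vanishes outside $X=[0,1]^d$. The functions $g\in L^2(w\,dx)$ for which $g^2w$ is bounded form a dense set $\cD$. For such $g$, (\ref{e:G}) gives $\cov(gG_R)\le R^{-d}\|g^2w\|_\infty$ in $L^2(w\,dx)$.

Choose an algebraic polynomial $p$ with $\|g-p\|_2^2\le\eta/4$. Form $\widetilde G_R$ from $G_R$ by replacing $\cos t$ and $\sin t$ with their Taylor polynomials of order $50dR$. For $|t|\le2\pi dR$ the remainders are at most $e^{-R}$. Hence, for large $R$,
\[
\IE\|gG_R-p\widetilde G_R\|_2^2\le2\|g-p\|_2^2+4e^{-2R}\|p\|_2^2\le\eta .
\]
We may therefore take $\Lambda_R=\{n:\deg\varphi_n\le50dR+\deg p\}$. This set has $O(R^d)$ elements, which gives (\ref{e:crit}) with $Y_l=X$.
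\end{proof}

\subsection{Uniformly bounded systems: proof of Theorem \ref{t:2}(a)}

Here we use all dyadic scales together, and the sets $\Lambda_j$ overlap. Fix $g\in C_c^\infty(0,1)$ and $\eta>0$. The constants $C$ below depend only on $g$, $\Phi$ and $\omega$. For $\beta>0$ put $R_j=\lfloor\beta2^j/\omega(2^j)\rfloor$. By (\ref{e:jack}) we can fix $\beta$ so that
\[
\IE\|gG_{R_j}-S_{2^j}(gG_{R_j})\|_2^2\le\eta\qquad\mbox{whenever } R_j\ge1 .
\]
Since $\sum_j1/\omega(2^j)=\infty$, the number
\[
\sigma=\Big(\sum_{j=1}^JR_j2^{-j}\Big)^{-1/2}
\]
tends to zero as $J\to\infty$. For $1\le j\le J$ put
\[
\epsilon_j=\sigma(R_j2^{-j})^{1/2},\qquad u_j=\epsilon_jgG_{R_j},\qquad\Lambda_j=\{1,\dots,2^j\}.
\]
The fields are taken independent, and $u_j=0$ if $R_j=0$. Then $\sum\epsilon_j^2=1$ and $\cov(u_j)\le C\sigma^22^{-j}$. So conditions (i) and (ii) of Lemma \ref{l:red} hold for large $J$.

Let $U_k=\sum_{j\ge k}u_j$. If $n\le 2^J$ and $k\geq1$ is the least integer with $n\le2^k$, then $S_nP=\sum_{j<k}P_j+S_nU_k$. Hence the inequality in (iii) holds with
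\[
Z=\max_{k\le J}Z_k,\qquad Z_k=\max_{n\le2^k}|S_nU_k| .
\]

Fix $0\le l\le k$, and let $I$ run over the dyadic intervals of length $2^l$ in $\{1,\dots,2^k\}$. Put $V_{I,j}(x)=\IE\,(S_Iu_j(x))^2$. By uniform boundedness and Bessel's inequality,
\[
V_{I,j}(x)\le\cov(u_j)\sum_{n\in I}\varphi_n(x)^2\le C\sigma^22^{l-j},\qquad\sum_I\int V_{I,j}\,dx\le C\epsilon_j^2 .
\]
Since $S_IU_k(x)$ is Gaussian, Minkowski's inequality gives
\begin{align*}
\sum_I\IE\int|S_IU_k|^4dx&=3\sum_I\int\Big(\sum_{j\ge k}V_{I,j}\Big)^2dx\\
&\le3\Big(\sum_{j\ge k}\Big(\sum_I\int V_{I,j}^2\,dx\Big)^{1/2}\Big)^2\le C\sigma^22^{l-k}b_k^2,
\end{align*}
where $b_k=\sum_{j\ge k}2^{(k-j)/2}\epsilon_j$. By Young's inequality, $\sum_kb_k^2\le C$.

Every set $\{1,\dots,n\}$ with $n\le2^k$ is a disjoint union of dyadic intervals of different lengths. Therefore
\[
\Big(\IE\int Z_k^4\,dx\Big)^{1/4}\le\sum_{l=0}^k\big(C\sigma^22^{l-k}b_k^2\big)^{1/4}\le C(\sigma b_k)^{1/2}.
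\]
Thus $\IE\int Z^4dx\le C\sigma^2$, and (iii) holds for large $J$. By Lemma \ref{l:red}, $\Phi$ is a Menshov system. \qed

\section{The correction theorem for eigenfunction expansions}\label{s:4}

In this section $\Phi$ is as in Theorem \ref{t:3} and $\mu(X)<\infty$. We first find localized functions with bounded Fourier sums. For this we estimate from below the Gaussian measure of the set of such functions, in the spirit of Kashin's use of volume estimates (cf. \cite{Ka89}).

\begin{lem}\label{l:bump}
For every compact $Y\subset X$ and $\varepsilon>0$ there is $c>0$ with the following property. For any open $A\subset Y$ with $\mu(A)\ge\varepsilon$ and any finite set $\Psi\subset L^2(\mu)$, there is $u\in C_c^\infty(A)$ orthogonal to $\Psi$ such that
\[
\|u\|_\infty\le1,\qquad S^*u\le1\ \mbox{ on } Y,\qquad\|u\|_2\ge c .
\]
\end{lem}

\begin{proof}
Cover $Y$ by finitely many closed unit coordinate cubes, each lying inside a chart. All constants below may depend on this covering and on $\varepsilon$, but not on $A$, $\Psi$ or the integer $R$.

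One of the cubes meets $A$ in a set whose Lebesgue measure is bounded below. Divide it into cubes of side $1/R$. Since $A$ is open, for large $R$ at least $2c_1R^d$ of these lie in $A$, where $c_1>0$. In the interior of each of them place a rescaled copy $b_i$ of a fixed smooth bump function. The $b_i$ have disjoint supports, and
\begin{equation}\label{e:b}
\|b_i\|_2^2\ge c_2R^{-d},\qquad\|(\cL^*)^sb_i\|_2^2\le C_sR^{2ms-d}\quad(s=0,1,\dots).
\end{equation}
Let $H$ be the space of vectors $z$ for which $u_z=\sum z_ib_i$ is orthogonal to $\Psi$. Take $R$ so large that $D=\dim H\ge c_1R^d$. Give $H$ its standard Gaussian measure $\IP$, so that $u_z$ is a Gaussian field.

Put $T_k=2^kR$ and split $\IN$ into the sets
\[
\Lambda_0=\{n:|\lambda_n|\le T_0^m\},\qquad\Lambda_k=\{n:T_{k-1}^m<|\lambda_n|\le T_k^m\}\quad(k\ge1).
\]
Let $s=d+2$ and $k\ge1$. A $\Phi$-polynomial $f$ with indices in $\Lambda_k$ equals $\cL^sf_1$, where $\|f_1\|_2\le T_{k-1}^{-ms}\|f\|_2$. By (\ref{e:b}) and the disjointness of the supports,
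\[
\IE\langle u_z,f\rangle^2\le\sum_i\langle(\cL^*)^sb_i,f_1\rangle^2\le CR^{-d}2^{-2msk}\|f\|_2^2 .
\]
For $k=0$ use (\ref{e:b}) with $s=0$. We obtain
\begin{equation}\label{e:covk}
\cov(S_{\Lambda_k}u_z)\le CR^{-d}2^{-(2d+4)k}\qquad(k\ge0).
\end{equation}

For each $k$ divide the covering cubes into cubes $Q$ of side $1/T_k$. There are at most $CT_k^d$ of them, and on each the Sobolev inequality reads
\[
\sup_Q|F|^2\le C\sum_{|\alpha|\le d}T_k^{d-2|\alpha|}\int_Q|\partial^\alpha F|^2dx .
\]
Apply it to all the Fourier sums of $S_{\Lambda_k}u_z$. Then use Lemma \ref{l:comp} with $c_n=\partial^\alpha\varphi_n(x)I_{\Lambda_k}(n)$, Lemma \ref{l:spec}(a) and (\ref{e:covk}). This gives
\[
\IE\sup_Q\big(S^*(S_{\Lambda_k}u_z)\big)^2\le CT_k^d\cov(S_{\Lambda_k}u_z)\le C2^{-(d+4)k}.
\]

For $t>0$ the sets
\[
K_{k,Q}=\{z\in H:\ S^*(S_{\Lambda_k}u_z)\le t2^{-k}\ \mbox{ on } Q\}
\]
are closed, convex and symmetric. By Chebyshev's inequality their complements have measures $p_{k,Q}\le Ct^{-2}2^{-(d+2)k}$. Hence $\sum_{k,Q}p_{k,Q}\le Ct^{-2}R^d$. We can fix $t$, independently of $A$, $\Psi$ and $R$, so that all $p_{k,Q}\le1/2$ and $\sum p_{k,Q}<D/8$. Proposition \ref{p:known}(c) yields
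\[
\IP\Big(\bigcap_{k,Q}K_{k,Q}\Big)\ge\prod_{k,Q}(1-p_{k,Q})\ge\exp\Big(-2\sum_{k,Q}p_{k,Q}\Big)>e^{-D/4}.
\]
On the other hand,
\[
\IP\{|z|^2\le D/4\}\le e^{D/4}\,\IE e^{-|z|^2}=e^{D/4}3^{-D/2}\le e^{-D/4}.
\]
So the intersection contains a vector $z$ with $|z|^2>D/4$. For this vector $S^*u_z\le2t$ on $Y$, and $\|u_z\|_2^2\ge c_1c_2/4$. Since $u_z$ is supported in $Y$, Lemma \ref{l:spec}(b) gives $\|u_z\|_\infty\le2t$. Take $u=u_z/(2t)$.
\end{proof}

The next proof adapts the energy increment scheme of F. Nazarov and A. Olevskii \cite{NO}, which was applied to correction theorems in \cite{KP}.

\begin{lem}\label{l:corr}
Let $f$ be continuous with $|f|\le1$, let $Y\subset X$ be compact, and let $0<\varepsilon<1$. There is $F\in C_c^\infty(X)$ with
\[
\mu\{|f-F|>1/4\}\le\varepsilon,\qquad\|F\|_\infty+\sup_YS^*F\le B/\varepsilon,
\]
where $B$ depends only on $\mu(X)$.
\end{lem}

\begin{proof}
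Enlarge $Y$ so that its interior $Y^\circ$ satisfies $\mu(X\setminus Y^\circ)\le\varepsilon/3$. Put $K=1+3\mu(X)/\varepsilon$. Starting from $F_0=0$ and $N_0=0$, we construct $F_i\in C_c^\infty(X)$ and increasing integers $N_i$ such that $v_i=f-F_i$ satisfies
\[
|v_i|\le K,\qquad\|v_i\|_1=\|f\|_1,
\]
and $|S_nF_i-F_i|\le1$ on $Y$ for all $n\ge N_i$.

Given $F_i$, consider the open set
\[
A_i=\{x\in Y^\circ:\ 1/4<|v_i(x)|<K-1/4\}.
\]
If $\mu(A_i)<\varepsilon/3$, stop and put $F=F_i$. Otherwise take $u_{i}\in C_c^\infty(A_i)$ from Lemma \ref{l:bump}, orthogonal to $v_i$, $\sgn v_i$ and $\varphi_1,\dots,\varphi_{N_i}$. Put $F_{i+1}=F_i+u_i/4$ and choose $N_{i+1}$ by Lemma \ref{l:spec}(b). Then
\[
|v_{i+1}|=|v_i|-\tfrac14u_i\sgn v_i\le K,\qquad\|v_{i+1}\|_1=\|v_i\|_1 .
\]
Moreover $\|v_{i+1}\|_2^2\ge\|v_i\|_2^2+c^2/16$, with $c$ independent of $i$. As $\|v_i\|_2^2\le K^2\mu(X)$, the process stops.

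At the last step, $\{|v_i|>1/4\}$ is covered by $A_i$, $X\setminus Y^\circ$ and $\{|v_i|\ge K-1/4\}$. Each of these sets has measure at most $\varepsilon/3$, the third by Chebyshev's inequality.

Finally, $|F_i|\le K+1$ for all $i$. If $N_i\le n\le N_{i+1}$, then $S_nF=S_nF_i+S_nu_i/4$, so $|S_nF|\le K+3$ on $Y$. For $n$ beyond the last $N_i$ we have $|S_nF|\le K+2$ on $Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:3}{\rm(b)}]
We may assume $\varepsilon<1$. By Luzin's theorem, $f$ agrees with a bounded continuous function $f_1$ outside a set of measure at most $\varepsilon/2$. By homogeneity we may assume $|f_1|\le1/4$. Let $Y_k$ be compact sets with $Y_k\subset Y_{k+1}^\circ$ and union $X$.

Given a continuous $f_k$ with $|f_k|\le4^{-k}$, apply Lemma \ref{l:corr} to $4^kf_k$, $Y_k$ and $2^{-k-1}\varepsilon$. We obtain $F_k\in C_c^\infty(X)$ with
\begin{equation}\label{e:Fk}
\|F_k\|_\infty+\sup_{Y_k}S^*F_k\le2^{1-k}B/\varepsilon,
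\end{equation}
such that $|f_k-F_k|\le4^{-k-1}$ outside a set $E_k$ of measure at most $2^{-k-1}\varepsilon$. Let $f_{k+1}$ be the truncation of $f_k-F_k$ at the levels $\pm4^{-k-1}$, and continue.

The function $F=\sum_kF_k$ is bounded and continuous, and it equals $f_1$ outside $\bigcup_kE_k$. We have $S_nF-F=\sum_k(S_nF_k-F_k)$. On any compact set each term tends to zero uniformly, by Lemma \ref{l:spec}(b). By (\ref{e:Fk}) the tails of this sum are small there, uniformly in $n$. Hence $S_nF\to F$ uniformly on compact sets.
\end{proof}

\section{Construction of the Euclidean systems}\label{s:5}

The construction depends on positive integers $d_m$ and on powers of four $L_m\ge4$, $m\in\IN$, such that
\begin{equation}\label{e:L}
\sum_m1/L_m<\infty .
\end{equation}
They will be specified at the end. Put $D_0=0$ and $D_m=d_1+\dots+d_m$. When $m$ is fixed we usually omit it from the notation.

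\subsection{Construction of an auxiliary CONS}

For given $m$, let $J$ run over the $L-1$ dyadic intervals in $\{1,\dots,L\}$ with $|J|\ge2$. Let $h_J$ equal $1$ on the left half of $J$, $-1$ on the right half, and $0$ elsewhere. Call $J$ \emph{long} if $|J|\ge2\sqrt L$. There are $L/\ell$ intervals of length $\ell$, so
\[
\sum_{J\ \mathrm{long}}|J|^{-1}\le1/3 .
\]

Choose integers $p_m\ge D_m$ with $p_{m+1}-p_m\ge\log_2L_m+d_m(L_m-1)$. The functions $r_p$ with $p_m\le p<p_{m+1}$ are reserved for the $m$-th block. The first $\log_2L$ of them divide $[0,1]$ into $L$ sets of measure $1/L$. From these sets we form pairwise disjoint sets $E_J$, one for each long $J$, with
\[
|E_J|=|J|^{-1}.
\]
The next $d(L-1)$ Rademacher functions are labelled $r_{J,i}$, $1\le i\le d$. Those with $i=1$ come first, then those with $i=2$, and so on. Put
\[
e_{J,i}=w_Jr_{J,i},\qquad w_J=\begin{cases}\big(\tfrac12+\tfrac12|J|I_{E_J}\big)^{1/2}&\mbox{if $J$ is long},\\ 1&\mbox{otherwise}.\end{cases}
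\]

If $r_{J,i}=r_p$, then $e=e_{J,i}$ is a unit vector in $\cE^{p+1}\ominus\cE^p$, and $\langle r_p,e\rangle>0$. For such $p$ define
\[
\psi_{2^p}=e,\qquad\psi_n=W_n-\frac{\langle W_n,e\rangle}{1+\langle r_p,e\rangle}(r_p+e)\quad(2^p<n<2^{p+1}).
\]
Up to the sign of $\psi_{2^p}$, these are the images of the $W_n$ under the reflection in the hyperplane orthogonal to $r_p+e$. So they form an orthonormal basis of $\cE^{p+1}\ominus\cE^p$. For all remaining $n\geq0$ put $\psi_n=W_n$. Then $\{\psi_n\}_{n\ge0}$ is a CONS.

Denote by $\xi_1,\xi_2,\dots$ the functions $\psi_n$ which are not among the $e_{J,i}$ of any block, in their natural order. At least $2^p-p\ge p$ of them lie in $\cE^p$. Hence
\begin{equation}\label{e:past}
\xi_1,\dots,\xi_{D_m}\in\cE^{p_m}.
\end{equation}

\begin{lem}\label{l:psi}
We have $\|\xi_k\|_\infty\le3$ for all $k$, and
\[
\Big\|\sup_k\Big|\sum_{n\le k}c_n\psi_n\Big|\Big\|_2\le C|c|\qquad(c\in l^2).
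\]
\end{lem}

\begin{proof}
Let $r_p=r_{J,i}$ and $2^p<n<2^{p+1}$. If $J$ is not long, then $\psi_n=W_n$. If $J$ is long, then $0\le w_J-2^{-1/2}\le|J|^{1/2}I_{E_J}$. Since $W_nr_p$ has mean zero, $|\langle W_n,e\rangle|\le|J|^{-1/2}$. Also $|r_p+e|\le2|J|^{1/2}$. This proves the first assertion.

The sums over $n<2^p$ form a martingale, to which Doob's inequality applies. Let $c^{(p)}=(c_n)_{2^p\le n<2^{p+1}}$. A sum over $2^p\le n\le k$, where $k<2^{p+1}$, either equals the corresponding Walsh sum or differs from it by at most $|c^{(p)}|\,(|e-r_p|+|e+r_p|)$. By Proposition \ref{p:known}(a), the maximum of these sums has $L^2$ norm at most $C|c^{(p)}|$. It remains to add the squares over $p$.
\end{proof}

\subsection{Construction of the system $\Theta$}

The $m$-th block consists of the functions
\[
\theta_{s,i}=L^{-1/2}\xi_{D_{m-1}+i}+\sum_J|J|^{-1/2}h_J(s)\,e_{J,i}\qquad(1\le s\le L,\ 1\le i\le d).
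\]
For fixed $i$ they are obtained from $\xi_{D_{m-1}+i}$ and the $e_{J,i}$ by the orthogonal Haar matrix. So all the blocks together form a CONS. Let $\Theta$ be this system ordered lexicographically by $(m,s,i)$, and let $\Theta'$ be the same system ordered lexicographically by $(m,i,s)$.

For long $J$ write $w_J=\kappa_J+\kappa_J'|J|^{1/2}I_{E_J}$, where $\kappa_J=2^{-1/2}$ and $0\le\kappa_J'\le1$. For the other $J$ put $\kappa_J=1$. Then
\begin{equation}\label{e:dec}
\theta_{s,i}=L^{-1/2}\xi_{D_{m-1}+i}+\rho_{s,i}+\tau_{s,i},
\end{equation}
where
\[
\rho_{s,i}=\sum_J\kappa_J|J|^{-1/2}h_J(s)r_{J,i},\qquad\tau_{s,i}=\sum_{J\ \mathrm{long}}\kappa_J'h_J(s)I_{E_J}r_{J,i}.
\]
The sets $E_J$ are disjoint, so $|\tau_{s,i}|\le1$. Therefore
\[
|\theta_{s,i}|\le\frac32+\sum_{k\ge1}2^{-k/2}+1<5 .
\]

Consider a series in $\Theta$, with coefficients $a_{s,i}$ in the $m$-th block. Put $a_s=(a_{s,i})_i\in\IR^d$ and $\cM_m^2=\sum_s|a_s|^2$. The sum of the block is
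\begin{equation}\label{e:block}
\sum_i\beta_{m,i}\,\xi_{D_{m-1}+i}+\sum_{J,i}b_{m,J,i}\,e_{J,i},
\end{equation}
where the vectors $\beta_m$ and $b_m$ satisfy
\[
\beta_m=L^{-1/2}\sum_sa_s,\qquad|\beta_m|^2+|b_m|^2=\cM_m^2 .
\]

\begin{prop}\label{p:conv}
If $\sum_m\cM_m^2<\infty$, the series converges a.e.
\end{prop}

\begin{proof}
By (\ref{e:block}) and Lemma \ref{l:psi}, the partial sums at the ends of the blocks converge a.e. Let $\sigma_m^*$ be the largest modulus of an initial sum of the $m$-th block. By the Borel--Cantelli lemma it suffices to prove that
\begin{equation}\label{e:weak}
|\{\sigma_m^*>\lambda\}|\le C\cM_m^2/\lambda^2\qquad(\lambda>0).
\end{equation}
We prove this for each of the three terms in (\ref{e:dec}).

The maximal function of the first term is at most
\[
L^{-1/2}\sum_s\max_k\Big|\sum_{i\le k}a_{s,i}\xi_{D_{m-1}+i}\Big| .
\]
By Lemma \ref{l:psi} its $L^2$ norm is at most $CL^{-1/2}\sum_s|a_s|\le C\cM_m$.

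For the second term, Khintchine's inequality and the orthogonality of the Haar matrix give $\|\sum c_{s,i}\rho_{s,i}\|_4\le3^{1/4}|c|$ for all $c$. So Proposition \ref{p:known}(b) applies.

The maximal function $\tau^*$ of the third term vanishes outside $\bigcup E_J$. On $E_J$ it is at most
\[
\sum_{s\in J}\max_k\Big|\sum_{i\le k}a_{s,i}r_{J,i}\Big| .
\]
This function is independent of $E_J$, and its $L^4$ norm is at most $CA_J$, where $A_J=\sum_{s\in J}|a_s|$. For $t>0$ consider the long intervals with $A_J>t$. The minimal ones among them are disjoint, and each minimal interval $J_0$ satisfies $|J_0|^{-1}\le t^{-2}\sum_{s\in J_0}|a_s|^2$. Since $\sum_{J\supset J_0}|J|^{-1}\le2|J_0|^{-1}$, we get
\[
\sum_{J\ \mathrm{long},\ A_J>t}|J|^{-1}\le2\cM_m^2/t^2 .
\]
Consequently
\[
|\{\tau^*>\lambda\}|\le C\sum_{J\ \mathrm{long}}\frac{\min(A_J,\lambda)^4}{|J|\lambda^4}\le\frac C{\lambda^4}\int_0^\lambda4t^3\,\frac{2\cM_m^2}{t^2}\,dt=\frac{4C\cM_m^2}{\lambda^2}.
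\]
This proves (\ref{e:weak}).
\end{proof}

\begin{prop}\label{p:div}
If $\sum_m\cM_m^2=\infty$, the series diverges a.e.
\end{prop}

\begin{proof}
For $0<\epsilon<1$ put $\Omega_\epsilon=\{m:|\beta_m|\ge\epsilon\cM_m\}$. There are two cases.

\smallskip
\emph{Case 1: $\sum_{m\in\Omega_\epsilon}\cM_m^2=\infty$ for some $\epsilon$.}
By (\ref{e:L}) the sum remains infinite over the set $\Omega$ of those $m\in\Omega_\epsilon$ for which $\cM_m^2\ge1/L_m$. Put $t_m=\min(1/2,\cM_m)$. Then $\sum_{m\in\Omega}t_m^2=\infty$.

Fix $m\in\Omega$, and let $\ell$ be the power of two with
\[
\sqrt L/t_m\le\ell<2\sqrt L/t_m .
\]
Then $2\sqrt L\le\ell\le L$, so the intervals of length $\ell$ are long. Let $H$ run over their $Q=2L/\ell$ halves, and put $V_H=\sum_{s\in H}a_s$. We have
\[
\sum_H|V_H|\ge\sqrt L\,|\beta_m|\ge\epsilon\sqrt L\,\cM_m,\qquad\sum_H|V_H|^2\le L\cM_m^2/Q .
\]
The halves with $|V_H|\ge\epsilon\sqrt L\cM_m/(2Q)$ contribute at least $\epsilon\sqrt L\cM_m/2$ to the first sum. By the Cauchy inequality there are at least $\epsilon^2Q/4$ of them. For each of them $|V_H|\ge\epsilon\cM_m/(4t_m)\ge\epsilon/4$. Thus at least $\epsilon^2L/(4\ell)$ intervals $J$ of length $\ell$ have a half $H$ with $|V_H|\ge\epsilon/4$. The corresponding sets $E_J$ have total measure at least
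\[
\epsilon^2L/(4\ell^2)\ge\epsilon^2t_m^2/16 .
\]

For such $J$ and $H$ consider $T_H=\sum_{s\in H}\sum_ia_{s,i}\theta_{s,i}$, which is a sum of consecutive terms of the series. Fix the values of all Rademacher functions except $r_{J,1},\dots,r_{J,d}$. By (\ref{e:past}), $T_H$ becomes a constant plus a Rademacher sum with coefficient vector $\pm|J|^{-1/2}w_JV_H$. On $E_J$ we have $|J|^{-1/2}w_J\ge2^{-1/2}$. There (\ref{e:PZ}) shows that $|T_H|\ge\epsilon/12$ with conditional probability at least $3/32$.

The sets $E_J$ are disjoint and independent of the $r_p$ with $p<p_m$. Hence the set
\[
\Gamma_m=\{x:\ \max_H|T_H(x)|\ge\epsilon/12\}
\]
occupies at least the fraction $3\epsilon^2t_m^2/512$ of every dyadic interval of length $2^{-p_m}$. It is itself a union of dyadic intervals of length $2^{-p_{m+1}}$. Therefore, for every $m_0$, the points which lie in no $\Gamma_m$ with $m\in\Omega$, $m\ge m_0$, form a set of measure at most
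\[
\prod_{m\in\Omega,\ m\ge m_0}\big(1-3\epsilon^2t_m^2/512\big)=0 .
\]
Almost every point lies in infinitely many $\Gamma_m$, and the series diverges at such points.

\smallskip
\emph{Case 2: $\sum_{m\in\Omega_\epsilon}\cM_m^2<\infty$ for all $\epsilon$.}
Put $B_n^2=\sum_{m\le n}\cM_m^2$. Then $B_n\to\infty$ and
\begin{equation}\label{e:small}
\sum_{m\le n}|\beta_m|^2=o(B_n^2).
\end{equation}
Suppose that the series converges on a set $E$ of positive measure. Let $U_n$ be the sum over $m\le n$ of the second terms in (\ref{e:block}). By (\ref{e:small}) the sum of the first terms has $L^2$ norm $o(B_n)$. Hence $U_n/B_n\to0$ in measure on $E$.

Choose $m_0$ and a dyadic interval $\Delta$ of length $2^{-p_{m_0}}$ with $|\Delta\setminus E|\le|\Delta|/32$. On $\Delta$, fix the values of all Rademacher functions except the $r_{J,i}$ of the blocks $m\ge m_0$. Then $U_n$ is a constant plus a Rademacher sum. Since $w_J^2\ge1/2$, the squared norm of its coefficient vector is at least $\frac12\sum_{m_0\le m\le n}|b_m|^2$. By (\ref{e:small}) this exceeds $B_n^2/4$ for large $n$. So (\ref{e:PZ}) gives $|U_n|\ge B_n/4$ on a subset of $\Delta$ of measure at least $3|\Delta|/32$. This subset meets $E$ in measure at least $|\Delta|/16$, a contradiction.
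\end{proof}

Thus $\Theta$ is a uniformly bounded complete Euclidean system for every choice of the parameters satisfying (\ref{e:L}).

\subsection{Proof of Theorems \ref{t:1}(b) and \ref{t:2}(b)}

For $k=D_{m-1}+i$ call $\{\theta_{s,i}\}_{s=1}^{L_m}$ the $k$-th group. The span of the first $k$ groups contains $\xi_1,\dots,\xi_k$ and the first $k$ of the functions $e_{J,i}$. Hence it contains $\psi_0,\dots,\psi_{k-1}$, and so it contains a space $\cE^p$ with $2^p>k/2$. Consequently, in either ordering,
\begin{equation}\label{e:rate}
\delta_n\le2/k\quad\mbox{if the first $n$ functions include the first $k$ groups.}
\end{equation}

To prove Theorem \ref{t:1}(b), take $L_m=4^m$ and choose $d_m$ so large that $\omega(D_m)\ge4^{m+1}$. Suppose that the first $n$ functions of $\Theta'$ include exactly $k$ complete groups, where $D_m\le k<D_{m+1}$ and $m\ge1$. Then $k\le n\le(k+1)L_{m+1}$, and (\ref{e:rate}) gives
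\[
n\delta_n(\Theta')\le4L_{m+1}\le4\omega(D_m)\le4\omega(n).
\]
So $\Phi=\Theta'$ has the required rate, and its rearrangement $\Theta$ is Euclidean.

To prove Theorem \ref{t:2}(b), take $d_m=2^m$, and let $L_m$ be the least power of four which is at least $\max(4,\omega(2^{m-1}))$. Condition (\ref{e:L}) follows from $\sum1/(n\omega(n))<\infty$. The first $m$ blocks contain $n_m$ functions, where $2^m\le n_m\le2^{m+1}L_m$, and they consist of $D_m\ge2^m$ groups. For $n_m\le n<n_{m+1}$, (\ref{e:rate}) gives
\[
n\delta_n(\Theta)\le8L_{m+1}\le C\omega(2^m)\le C\omega(n).
\]
This completes the proofs of Theorems \ref{t:1} and \ref{t:2}. \qed

\begin{thebibliography}{99}

\bibitem{Ar} F.G. Arutyunyan, \emph{Representation of measurable functions almost everywhere by convergent series}, Math. USSR-Sb. \textbf{19} (1973), 469--508.

\bibitem{AGR} Z. Avetisyan, M. Grigoryan, M. Ruzhansky, \emph{Approximations in $L^1$ with convergent Fourier series}, Math. Z. \textbf{299} (2021); arXiv:1810.06047.

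\bibitem{CK} M. Christ, A. Kiselev, \emph{Maximal functions associated to filtrations}, J. Funct. Anal. \textbf{179} (2001), 409--425.

\bibitem{Ka76} B.S. Kashin, \emph{On a complete orthonormal system}, Math. USSR-Sb. \textbf{28} (1976), 315--324.

\bibitem{Ka89} B.S. Kashin, \emph{Analogue of Men'shov's theorem ``on correction'' for discrete orthonormal systems}, Math. Notes \textbf{46} (1989), 934--939.

\bibitem{K04} K.S. Kazarian, \emph{A complete orthonormal system of divergence}, J. Funct. Anal. \textbf{214} (2004), 284--311.

\bibitem{K06} K.S. Kazarian, \emph{A problem of Ul'yanov}, Sb. Math. \textbf{197} (2006), 1805--1826.

\bibitem{K19} K.S. Kazarian, \emph{A uniformly bounded complete Euclidean system}, arXiv:1901.01440.

\bibitem{KP} S.V. Kislyakov, P.S. Perstneva, \emph{Indicator functions with uniformly bounded Fourier sums and large gaps in the spectrum}, arXiv:2006.02561.

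\bibitem{LM} R. Lata{\l}a, D. Matlak, \emph{Royen's proof of the Gaussian correlation inequality}, in: Geometric Aspects of Functional Analysis, Lecture Notes in Math. \textbf{2169}, Springer, 2017, 265--275.

\bibitem{M41} D.E. Menshov, \emph{Sur la repr\'esentation des fonctions mesurables par des s\'eries trigonom\'etriques}, Mat. Sb. \textbf{9} (1941), 667--692.

\bibitem{M42} D.E. Menshov, \emph{Sur la convergence uniforme des s\'eries de Fourier}, Mat. Sb. \textbf{11} (1942), 67--96.

\bibitem{NO} F. Nazarov, A. Olevskii, \emph{A function with support of finite measure and ``small'' spectrum}, in: 50 Years with Hardy Spaces, Birkh\"auser, 2018.

\bibitem{O66} A.M. Olevskii, \emph{On an orthonormal system and its applications}, Mat. Sb. \textbf{71} (1966), 297--336.

\bibitem{Po} N.B. Pogosyan, \emph{Representation of measurable functions by orthogonal series}, Math. USSR-Sb. \textbf{27} (1975), 93--102.

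\bibitem{Ro} T. Royen, \emph{A simple proof of the Gaussian correlation conjecture extended to some multivariate gamma distributions}, Far East J. Theor. Stat. \textbf{48} (2014), 139--145.

\bibitem{Sj} P. Sj\"olin, \emph{An inequality of Paley and convergence a.e. of Walsh--Fourier series}, Ark. Mat. \textbf{7} (1969), 551--570.

\bibitem{T60} A.A. Talalyan, \emph{The representation of measurable functions by series}, Russian Math. Surveys \textbf{15}:5 (1960), 75--136.

\bibitem{TO} A.A. Talalyan, R.I. Ovsepian, \emph{The representation theorems of D.E. Men'shov and their impact on the development of the metric theory of functions}, Russian Math. Surveys \textbf{47}:5 (1992), 13--47.

\bibitem{Ta} M.E. Taylor, \emph{Partial Differential Equations I}, 2nd ed., Springer, 2011.

\bibitem{U64} P.L. Ul'yanov, \emph{Solved and unsolved problems in the theory of trigonometric and orthogonal series}, Russian Math. Surveys \textbf{19}:1 (1964), 1--62.

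\end{thebibliography}

\end{document}
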